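\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\pa}{\parallel}

\title[Critical points of elastic and dipolar lattice models]{Landau theory and the Larkin--Khmelnitskii logarithms\\ for elastic and dipolar lattice models\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Renormalisation group; gradient model; Cauchy--Born rule; ferroelastic transition; dipolar ferromagnet; logarithmic corrections}

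\begin{document}

\begin{abstract}
We determine the critical behaviour of a family of weakly coupled lattice models in three dimensions. It contains finite range gradient models with a double-well potential and the uniaxial dipolar ferromagnet. We construct a critical point at which the free energy loses its uniform convexity, and we compute the singular part of the free energy in a full neighbourhood of this point, on both sides of the transition.

If the soft wave vectors form a line, Landau's theory is asymptotically exact. If they form a plane, we obtain the logarithmic corrections predicted by Larkin and Khmelnitskii in 1969, including the susceptibility $t^{-1}|\log t|^{1/3}$ and the universal amplitude ratio $1/4$. We also prove Gaussian scaling limits above and at the critical point. For the scalar gradient model the limit is a free field above the critical point and a smectic field at it.

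The proofs use a renormalisation group analysis with anisotropic blocks, which is given in full.
\end{abstract}

\maketitle

\section{Introduction}

We pursue two connected questions.

The first is how the Cauchy--Born rule breaks down at positive temperature. A gradient model is a random displacement field on $\Z^d$ whose energy depends only on differences of displacements. Uniform convexity of its free energy expresses the stability of homogeneous deformations. For uniformly convex interactions the free energy is uniformly convex and the fluctuations converge to a Gaussian free field \cite{FS,NS,GOS}. For non-convex interactions, uniform convexity is known for a class of potentials at high temperature \cite{CDM}. The free field limit at zero tilt was recently proved for a large class of monotone potentials \cite{BCS}, and first order transitions occur in examples \cite{BK}.

Our starting point is the work of Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. They prove both uniform convexity and the free field limit at low temperature near a non-degenerate minimum of the energy. Their theorems do not apply when an elastic modulus tends to zero, as it does at a ferroelastic transition. In three dimensions, Cowley \cite{Cow} and Folk, Iro and Schwabl \cite{FIS} predicted that such a transition obeys Landau's theory exactly when the soft wave vectors form a line, and up to logarithms when they form a plane.

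The second question concerns uniaxial ferroelectrics and ferromagnets with dipolar forces, whose soft wave vectors also form a plane. In 1969 Larkin and Khmelnitskii \cite{LK} predicted that in these three-dimensional systems the susceptibility behaves as $t^{-1}|\log t|^{1/3}$ and the specific heat as $|\log|t||^{1/3}$, where $t$ is the distance to the critical point; see also \cite{Ah}. The amplitudes of the specific heat above and below the transition should have the ratio $1/4$. This became a classical test of the renormalisation group. Measurements on LiTbF$_4$ gave $0.34\pm0.03$ for the power of the logarithm and $0.24\pm0.01$ for the ratio \cite{AKG}.

The closest rigorous results concern the weakly coupled nearest neighbour $\varphi^4$ model on $\Z^4$. Its critical theory was constructed in \cite{GK,FMRS}. Logarithmic corrections were proved on the high temperature side in \cite{HT,BBS} and on the critical isotherm in \cite{Loh}. We know of no rigorous determination of the critical behaviour of the three-dimensional elastic or dipolar models. Their interactions take both signs, so ferromagnetic correlation inequalities are not available. Their scaling is anisotropic, and it changes at the correlation length.

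We prove both predictions, for the free energy and the susceptibility of weakly coupled quartic models. The results are stated in Section~\ref{s:results}. The renormalisation map is defined in Section~\ref{s:setup} and estimated in Sections~\ref{s:step} and~\ref{s:second}. Section~\ref{s:tune} constructs the critical trajectory and its neighbours, and Section~\ref{s:proofs} derives the main results.

\section{Setting and Main Results}\label{s:results}

\subsection{General setup}
Fix $p\in\{1,2\}$, $\gamma>0$ and $b\in[0,1]$. We split wave vectors as $k=(k_\pa,k_\perp)\in\R^p\times\R^{3-p}$, and likewise sites and forward differences $\nabla$. Put
\[
\lambda_\pa=\sum_{i\le p}4\sin^2\tfrac{k_i}2,\qquad
\lambda_\perp=\sum_{i>p}4\sin^2\tfrac{k_i}2,\qquad
\omega=\lambda_\pa+b\lambda_\perp .
\]
On a discrete torus $T$, let $\zeta$ be the centred Gaussian field whose covariance has the symbol
\begin{equation}\label{e:model}
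\frac{\omega}{\gamma\lambda_\perp+\omega^2}\qquad(k\ne0).
\end{equation}
Here and below, covariances vanish on the mode $k=0$. The field $s=m+\zeta$ therefore has spatial mean $m\in\R$. For $g>0$ and $\nu\in\R$, the free energy on $T_N=(\Z/2^N\Z)^3$ is
\begin{equation}\label{e:f}
f_N(\nu,m)=-\frac1{|T_N|}\log\E\exp\Big(-\sum_{x\in T_N}\big(g\,s(x)^4+\nu\,s(x)^2\big)\Big).
\end{equation}
We write $\langle\cdot\rangle_{\nu,T}$ for the corresponding Gibbs expectation with $m=0$. We also use the torus $T_N^*$, which has side $2^N$ in the first $p$ directions and side $4^N$ in the others.

\begin{example}[A scalar gradient model]\label{x:scalar}
For $\varphi:T\to\R$ put $s=m+\nabla_1\varphi$ and consider the Hamiltonian
\[
\sum_x\Big(\frac\gamma2|\nabla_\perp\varphi|^2+\frac12(\nabla_1^2\varphi)^2+gs^4+\nu s^2\Big).
\]
This is a generalised gradient model in the sense of \cite{ABKM}, and it is non-convex for $\nu<0$. It is the case $p=1$, $b=0$, and up to a constant $f_N$ is its free energy at tilt $(m,0,0)$. By rescaling $\varphi$, small $g$ is the same as low temperature.
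\end{example}

\begin{example}[A vector gradient model]
For $\varphi:T\to\R^2$ put $s=m+\nabla_1\varphi_1+\nabla_2\varphi_2$. The Hamiltonian
\[
\sum_x\Big(\frac\gamma2|\nabla_3\varphi|^2+\frac12(\nabla_2^*\varphi_1-\nabla_1^*\varphi_2)^2+\frac12|\nabla_\pa s|^2+gs^4+\nu s^2\Big)
\]
gives the case $p=2$, $b=0$.
\end{example}

\begin{example}[The uniaxial dipolar ferromagnet]
The Hamiltonian
\[
\sum_x\Big(\frac12|\nabla s|^2+gs^4+\nu s^2\Big)+\frac\gamma2\big(\nabla_3s,(-\Delta)^{-1}\nabla_3s\big)
\]
at fixed magnetisation $m$ is the case $p=2$, $b=1$. It is the lattice form of the model in \cite{LK}.
\end{example}

\subsection{Main results}
For $g>0$, let $\Phi(\tau,g,\cdot)$ be the convex envelope of Landau's polynomial:
\[
\Phi(\tau,g,m)=\begin{cases}-\tau^2/(4g)&\text{if }2gm^2\le-\tau,\\ \tau m^2+gm^4&\text{otherwise.}\end{cases}
\]
There is $g_*=g_*(\gamma,b)>0$ such that for every $g\in(0,g_*)$ there are $\nu_c\in\R$, constants $\mathsf a,\mathsf g>0$ and $f_0,f_1,f_2\in\R$ for which the next four theorems hold. We write $\nu=\nu_c+t$. The symbol $f(t,m)$ stands for either the upper or the lower limit of $f_N(\nu_c+t,m)$ as $N\to\infty$, and the statements hold for both.

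\begin{theorem}[Landau theory]\label{t:landau}
Let $p=1$. As $(t,m)\to(0,0)$,
\[
f(t,m)=f_0+f_1t+f_2t^2+\Phi(\mathsf at,\mathsf g,m)+o(t^2+m^4).
\]
\end{theorem}

\begin{theorem}[Larkin--Khmelnitskii theory]\label{t:LK}
Let $p=2$ and $\mathsf L=-\log(|t|+m^2)$. As $(t,m)\to(0,0)$,
\[
f(t,m)=f_0+f_1t-\frac{\mathsf a^2}{12\mathsf g}\,t^2\mathsf L^{1/3}
+\Phi\Big(\frac{\mathsf at}{\mathsf L^{1/3}},\frac{\mathsf g}{\mathsf L},m\Big)
+o\Big(t^2\mathsf L^{1/3}+\frac{m^4}{\mathsf L}\Big).
\]
\end{theorem}

In particular, for $p=2$ the singular part of $f(t,0)$ is asymptotic to $-A_\pm t^2|\log|t||^{1/3}$ as $t\to0\pm$. Here $A_+=\mathsf a^2/(12\mathsf g)$ and $A_-=\mathsf a^2/(3\mathsf g)$, so that
\[
A_+/A_-=1/4 .
\]

The next result concerns the elastic modulus, which for the magnet is the inverse susceptibility.

\begin{theorem}[The modulus]\label{t:modulus}
For all small $t>0$ the limit $\kappa(t)=\lim_{N\to\infty}\partial_m^2f_N(\nu_c+t,0)$ exists and is positive. As $t\downarrow0$,
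\[
\kappa(t)\sim2\mathsf at\quad(p=1),\qquad\qquad
\kappa(t)\sim2\mathsf at\,|\log t|^{-1/3}\quad(p=2).
\]
\end{theorem}

\begin{theorem}[Scaling limits]\label{t:scaling}
Let $\psi(x)=\sum_{k\ne0}\hat\psi(k)e^{ik\cdot x}$ be a real trigonometric polynomial on $(\R/\Z)^3$.

{\rm(i)} Let $t>0$ be small, $\psi_N(x)=|T_N|^{-1/2}\psi(2^{-N}x)$ and $\omega_0=|k_\pa|^2+b|k_\perp|^2$. Then
\[
\lim_{N\to\infty}\log\big\langle e^{(\psi_N,s)}\big\rangle_{\nu_c+t,T_N}
=\frac12\sum_k\frac{\omega_0\,|\hat\psi(k)|^2}{\gamma|k_\perp|^2+\kappa(t)\omega_0}.
\]

{\rm(ii)} Let $\psi_N(x)=2^{-N}|T^*_N|^{-1/2}\psi(2^{-N}x_\pa,4^{-N}x_\perp)$. There is a symmetric $p\times p$ matrix $q$ with $|q|\le\frac12$, independent of $\psi$, such that
\[
\lim_{N\to\infty}\log\big\langle e^{(\psi_N,s)}\big\rangle_{\nu_c,T^*_N}
=\frac12\sum_k\frac{|k_\pa|^2\,|\hat\psi(k)|^2}{\gamma|k_\perp|^2+|k_\pa|^2\,k_\pa\cdot(1+q)k_\pa}.
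\]
\end{theorem}

In Example~\ref{x:scalar}, the displacement $\varphi$ thus has the free field covariance $(\gamma|k_\perp|^2+\kappa(t)k_1^2)^{-1}$ all the way to the critical point. At that point it has the covariance $(\gamma|k_\perp|^2+(1+q)k_1^4)^{-1}$ of a smectic.

\begin{remark}[What is not proved]
For $t<0$ the theorems give the height and the width of the plateau of $f(t,\cdot)$, but its flatness only up to the stated error. We do not prove long range order at a fixed $t<0$. The law for the specific heat is obtained for the free energy itself, and not for its second derivative in $t$. Finally, the coupling must be weak, and the gradient models above are not frame indifferent.
\end{remark}

\subsection{Explanation of the method}
The covariance \eqref{e:model} is approximately homogeneous when $k_\perp$ scales as $|k_\pa|^2$. A block of side $\ell$ in the first $p$ directions should therefore have side $\ell^2$ in the others. Its volume is $\ell^D$ with
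\[
D=6-p\in\{4,5\},
\]
and $D$ takes the place of the dimension in the power counting.

The polymer representation goes back to Brydges and Yau \cite{BY,Bry}. The use of two field scales, the weight on large polymers, the extraction of relevant terms and the removal of total derivatives follow Brydges and Slade \cite{BS}. The tuning of the covariance by a matrix $q$ follows \cite{ABKM}. The theorems of these works are stated for cubic blocks, so we prove what we need directly.

Four further ingredients are used. We construct a finite range decomposition for blocks of variable shape. We obtain the marginal flow by comparing the renormalisation map with an exact variance formula. We stop the flow just before the correlation length and evaluate the remaining integral with a supporting line of Landau's polynomial, which works for both signs of $t$. For $t>0$, we move the mass into the covariance in the middle of the flow and let the blocks cross over to isotropic growth.

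\section{Description of the Multiscale Analysis}\label{s:setup}

\subsection{Choice of parameters}
Constants $c,C$ depend only on $\gamma$ and $b$. We first choose a large power $L$ of $2$. Then we choose $\eta$ small, $A$ large and $\delta$ small, depending on $L$. The coupling $g$ is chosen last. Constants $C_L$, and those implied by $O(\cdot)$ and $\asymp$, may depend on $L$ but not on $g$ or on the scale.

Let $\xi\ge2$ be a power of $2$, or $\xi=\infty$. A finite $\xi$ is needed only in Section~\ref{s:massive}. For $\rho>0$ put $\rho^\perp=\rho\min(\rho,\xi)$. Let $\ell_j=2L^j$.

A \emph{$j$-block} is a box of the standard paving with sides $\ell_j$ in the first $p$ directions and $\ell_j^\perp$ in the others. It has $n_j$ sites. The ratios $L_\perp=\ell_{j+1}^\perp/\ell_j^\perp$ and $\Lambda=n_{j+1}/n_j$ satisfy
\begin{equation}\label{e:ratios}
L\le L_\perp\le L^2,\qquad L^3\le\Lambda\le LL_\perp^2 .
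\end{equation}
On a torus we use only those scales at which every side is at least $L$ blocks long.

A \emph{polymer} $X$ is a union of $j$-blocks, and $|X|_j$ is their number. Blocks \emph{touch} if they are equal or adjacent, also diagonally, and this defines connectedness. The union of the blocks touching $X$ is $X^+$.

For a multi-index $\alpha$ put $|\alpha|=|\alpha_\pa|_1+2|\alpha_\perp|_1$ and $\ell_j^\alpha=\ell_j^{|\alpha_\pa|_1}(\ell_j^\perp)^{|\alpha_\perp|_1}$. The degree of a polynomial in the coordinates is weighted in the same way. Define
\[
[s]_X=\max_{x\in X^+}\max_{|\alpha|\le4}\ell_j^\alpha|\nabla^\alpha s(x)|,
\]
and let $[s]'_X$ be the same maximum over $2\le|\alpha|\le4$. Note that
\begin{equation}\label{e:gain}
\ell_{j+1}^\alpha/\ell_j^\alpha\ \ge\ L,\ \ L_\perp,\ \ LL_\perp\qquad\text{for }|\alpha|\ge1,\ 2,\ 3\text{ respectively.}
\end{equation}

\subsection{Finite range decompositions}\label{s:frd}
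For a symmetric $p\times p$ matrix $q$, let $q(k)$ be the symbol of the form $\sum_x\nabla_\pa s\cdot q\nabla_\pa s$. Our reference covariance has the symbol $\omega/\cA$, where
\begin{equation}\label{e:A}
\cA=\gamma\lambda_\perp+\omega\,(\omega+q(k)),\qquad|q|\le\tfrac12 .
\end{equation}
Let $\rho(k)$ be the largest $\rho$ with $\rho|k_\pa|\le1$ and $\rho^\perp|k_\perp|\le1$. Then $\omega\le C\rho(k)^{-2}$, and $(\rho(k)^\perp)^{-2}$ is comparable to $|k_\perp|^2+|k_\pa|^4+\xi^{-2}|k_\pa|^2$. Hence, with $\xi=\infty$,
\begin{equation}\label{e:ell}
c\le(\rho(k)^\perp)^2\cA(k)\le C .
\end{equation}
We allow $\cA$ to be replaced once, from some scale $j_0\ge1$ on. The replacement must be an even trigonometric polynomial whose range is at most one $j_0$-block and which satisfies \eqref{e:ell} with a finite $\xi\ge\ell_{j_0}$. The constants in \eqref{e:ell} are fixed so as to cover \eqref{e:A} and \eqref{e:Anew}.

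The following product construction is in the spirit of \cite{BT}. For dyadic $\rho\ge1$, let $\rho_i=\rho$ for $i\le p$ and $\rho_i=\rho^\perp$ for $i>p$, and put
\[
F_\rho(k)=\prod_{i=1}^3\Big(\frac{\sin(\rho_ik_i/2)}{\rho_i\sin(k_i/2)}\Big)^6,\qquad
P_\rho=c_1\sum_{1\le\varrho\le\rho,\ \varrho\text{ dyadic}}(\varrho^\perp)^2F_\varrho .
\]
We have $F_1=1$ and $0\le F_\rho\le C\min(1,\rho(k)/\rho)^6$, and $F_\rho\ge c$ if $\rho\le\rho(k)$. So $P_\rho$ is comparable to $c_1\min(\rho^\perp,\rho(k)^\perp)^2$. For small $c_1$ this gives $0\le\cA P_\rho\le1$, and $\cA P_\rho\ge c$ when $\rho\ge\rho(k)$.

Choose an integer $p_0$ with $(1-c)^{p_0}\le2^{-40}$, and then a small $c_0>0$. With the product taken over dyadic $\rho\ge1$, define
\[
R_0=1,\qquad R_{j+1}=R_j\prod_{c_0\ell_j<\rho\le c_0\ell_{j+1}}(1-\cA P_\rho)^{p_0},
\]
\[
\hat C_{\ge j}=\omega R_j/\cA,\qquad\hat C_j=\omega(R_j-R_{j+1})/\cA .
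\]
Then $\hat C_j$ is a non-negative trigonometric polynomial which vanishes at $0$.

The range of $C_j$ is at most one third of a $(j+1)$-block in each direction. Indeed, the range of $R_j$, measured in $j$-blocks, is at most $10p_0c_0$. After a replacement of $\cA$ one must add $p_0(j-j_0)L^{j_0-j}\log_2L$. Both numbers are small.

By construction $R_j\le C\min(1,\rho(k)/\ell_j)^{40}$. Also $R_j-R_{j+1}\le p_0\cA\sum_\rho P_\rho$, where $\rho$ runs over the factors above. Therefore
\begin{equation}\label{e:symb}
\begin{split}
\hat C_{\ge j}&\le C\min(\rho(k),\xi)^2\min(1,\rho(k)/\ell_j)^{40},\\
\hat C_j&\le C_L\min(\ell_j,\xi)^2\min(1,\rho(k)/\ell_j)^{40}.
\end{split}
\end{equation}
For $\xi=\infty$ and small $c_0$ we also have
\begin{equation}\label{e:lowR}
1-R_j\le\tfrac12(\ell_j/\rho(k))^4 .
\end{equation}

We write $\E_j$ and $\E_{\ge j}$ for the Gaussian expectations with these covariances. The size of a fluctuation on scale $j$ is
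\[
\sigma_j=\min(\ell_j,\xi)\,n_j^{-1/2}.
\]
By \eqref{e:symb}, on $\Z^3$ the variance of $\ell_j^\alpha\nabla^\alpha\zeta(x)$ under $\E_{\ge j}$ is at most $C\sigma_j^2$ for $|\alpha|\le4$.

\begin{lemma}\label{l:gauss}
For small $\eta=\eta(L)$, put $\Xi(X)=\exp\big(\eta\sigma_j^{-2}\sum_{B\subset X}[\zeta]_B^2\big)$.

{\rm(a)} $\E_j\Xi(X)\le2^{|X|_j}$.

{\rm(b)} If $\xi=\infty$, the same bound holds for $\E_{\ge j}$ with $[\zeta]'_B$ in place of $[\zeta]_B$. Moreover $\E_{\ge j}[\zeta]_B^2\le C\sigma_j^2$ on $T_N$ for large $N$.

{\rm(c)} The bound in {\rm(a)} holds for $\E_{\ge j}$ if $\eta$ is allowed to depend on $|T|_j$.
\end{lemma}

\begin{proof}
The one-dimensional Sobolev inequality, applied in each direction, gives
\[
\max_{B^+}u^2\le Cn_j^{-1}\sum_{\alpha\in\{0,1\}^3}\sum_{x\in B^+}\big(\ell_j^\alpha\nabla^\alpha u(x)\big)^2 .
\]
So $\sigma_j^{-2}\sum_B[\zeta]^2_B$ is bounded by a quadratic form in derivatives of order at most $9$. By \eqref{e:symb}, relative to $C_j$ this form has norm at most $C_L$ and trace at most $C_L|X|_j$. The Gaussian determinant formula gives (a). It also gives (c), since $\rho(k)\le C|T|_j\ell_j$ for $k\ne0$.

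For $\xi=\infty$, a derivative of order at least $2$ contributes a factor $(\ell_j/\rho(k))^4$ when $\rho(k)\ge\ell_j$. This removes the singularity of $\hat C_{\ge j}$ and proves the first part of (b). For the second part, sum over dyadic shells in $\rho(k)$. The modes with $\rho(k)\ge\ell_j$ contribute at most
\[
C\sum_{\ell_j\le\rho\le2^N}\rho^{2-p}(\rho^{-2}+2^{-N})^{3-p}\le C\sigma_j^2+CN2^{-N}.\qedhere
\]
\end{proof}

\subsection{Norms and relevant Hamiltonians}
Fix a field scale $h>0$ and put $\|s\|_X=[s]_X/h$. For $\chi:T^n\to\mathbb C$, let $\|\chi\|_X$ be the maximum of $h^{-n}\ell_j^{\alpha_1+\dots+\alpha_n}|\nabla^{\alpha_1}\otimes\dots\otimes\nabla^{\alpha_n}\chi|$ over $(X^+)^n$ and $|\alpha_i|\le4$. For a smooth complex function $F$ of $s|_{X^+}$ put
\[
|F|_{X,s}=\sum_{n=0}^{12}\frac1{n!}\sup_{\|\chi\|_X\le1}|D^nF(s)\chi| .
\]
This norm is submultiplicative, and it decreases when $X$ is enlarged.

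Suppose that two such norms satisfy $\|\chi\|\le\theta\|\chi\|'$ in all degrees $n\ge r$, where $r\le12$. Let $F_{<r}$ be the Taylor polynomial of $F$ at $0$ of degree less than $r$. Taylor's formula gives
\begin{equation}\label{e:taylor}
|F-F_{<r}|'_s\le C\theta(1+\|s\|')^r\sup_{0\le u\le1}|F|_{us},\qquad
|F_{<r}|'_s\le(1+\|s\|')^r|F_{<r}|'_0 .
\end{equation}
These are general properties of tensor norms; see \cite[Appendix A]{ABKM}.

A \emph{relevant Hamiltonian} is an expression
\[
W=gs^4+\nu s^2+\nabla_\pa s\cdot z\nabla_\pa s+u+\sum_{1\le|\alpha|\le2}y_\alpha\nabla^\alpha(s^2),
\]
with complex coefficients and a symmetric matrix $z$. Its sum over the sites of $Y$ is $W(Y)$, and its norm is
\[
\|W\|_j=n_j\Big(|g|h^4+|\nu|h^2+|z|h^2\ell_j^{-2}+|u|+\sum_\alpha|y_\alpha|h^2/\ell_j^\alpha\Big).
\]

Unless stated otherwise, we use the field scale
\[
h_j=(\bar g_jn_j)^{-1/4}.
\]
Here $\bar g_j>0$ is a reference coupling with $|\bar g_{j+1}/\bar g_j-1|\le\delta$. For a block $B$ and a polymer $X$ put
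\[
M_B^2=\frac1{n_jh_j^2}\sum_{x\in B}s(x)^2,\qquad H_B=\frac{[s]'_B}{h_j},\qquad
G(X)=\exp\sum_{B\subset X}(H_B^2-M_B^2).
\]

An \emph{activity} $K$ assigns to each polymer $X$ an even smooth function of $s|_{X^+}$. It is invariant under translations by blocks and factorises over connected components. Its norm is
\[
\|K\|_j=\sup_{X\text{ connected}}\ \sup_s\ \Gamma(X)\,\frac{|K(X)|_{X,s}}{G(X,s)},\qquad
\Gamma(X)=A^{(|X|_j-8)_+}.
\]

A connected polymer is \emph{small} if it has at most $8$ blocks, and \emph{large} otherwise. The \emph{root} of a small polymer is its lexicographically first block. Let $B^*$ be the box of $15^3$ blocks centred at $B$. It contains every small polymer with root $B$.

\begin{lemma}\label{l:Pi}
Let $F$ be an even function of $s|_{(B^*)^+}$. There is a unique relevant Hamiltonian $\Pi F$ such that $F'=F-(\Pi F)(B)$ satisfies
\begin{equation}\label{e:irr}
F'(0)=0,\qquad D^2F'(0)\chi=0\ \text{ for polynomials $\chi$ of degree at most }2,\qquad D^4F'(0)1=0 .
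\end{equation}
For every field scale, $\|\Pi F\|_j\le C|F|_{B^*,0}$.
\end{lemma}

\begin{proof}
The first and last conditions determine $u$ and $g$. On a symmetric polynomial $\chi(x,x')$, the quadratic monomials act as $\nabla^\alpha[\chi(x,x)]$ with $|\alpha|\le2$, and as $(\nabla_i\otimes\nabla_l\chi)(x,x)$ with $i\le l\le p$. A monomial of order $r$ annihilates polynomials of degree less than $r$.

Consider homogeneous symmetric polynomials of degree $r\le2$. On them the monomials of order $r$ give constants, and these constants are coordinates. For $r=2$, the mixed derivatives give the coefficients of $x_ix_l'+x_lx_i'$, and $\chi(x,x)$ then determines the rest. After rescaling the coordinates by the block sides, the linear system is therefore block triangular. Its entries are bounded, and its diagonal blocks are invertible and independent of the scale.
\end{proof}

\subsection{Definition of the renormalisation map}
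For $v=(g,\tau,z)$ let
\[
V_j(v)={:}\,gs^4+\tau s^2+\nabla_\pa s\cdot z\nabla_\pa s\,{:}
\]
be Wick ordered with respect to the covariance $C_{\ge j}$ on $\Z^3$. We regard $\E_j$ as the convolution $F\mapsto\E_jF(\cdot+\zeta)$. Then $\E_jV_j(v)=V_{j+1}(v)$. With $V=V_j(v)$ and $I^X=e^{-V(X)}$, put
\[
I\circ K=\sum_XI^{T\setminus X}K(X).
\]

Given $(v,K)$, define
\begin{equation}\label{e:Q}
J(B)=\sum_{X\text{ small, root }B}e^{V(X)}\,\E_jK(X),\qquad Q=\Pi J(B),\qquad\tilde V=V_{j+1}(v)-Q .
\end{equation}
By translation invariance, $Q$ does not depend on $B$. Write $\tilde V=V_{j+1}(v_+)+S$, where $S$ is a constant $\Delta u$ plus total derivatives. Thus $S(T)=\Delta u\,|T|$.

Let $\overline X$ be the smallest $(j+1)$-polymer containing $X$. Put $\pi(X)=\overline{B^*}$ if $X$ is small with root $B$, and $\pi(X)=\overline X$ if $X$ is large. For general $X$, take the union over its components. We always have $X\subset\pi(X)$.

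Let $\tilde I^X=e^{-\tilde V(X)}$ and $\delta I(B)=I^B(s+\zeta)-\tilde I^B(s)$. Define
\begin{equation}\label{e:Kplus}
K_+(U)=e^{S(U)}\sum_{\substack{Y\cap Z=\emptyset\\ \pi(Y\cup Z)=U}}\tilde I^{U\setminus(Y\cup Z)}\ \E_j\Big[K(Z,s+\zeta)\prod_{B\subset Y}\delta I(B)\Big].
\end{equation}
Expanding $I^B(s+\zeta)=\tilde I^B+\delta I(B)$ gives
\begin{equation}\label{e:RG}
\E_j(I\circ K)=e^{-\Delta u|T|}\,I_+\circ K_+,\qquad I_+^U=e^{-V_{j+1}(v_+)(U)} .
\end{equation}
The map $\pi$ sends connected polymers to connected polymers. Together with the range of $C_j$, this shows that $K_+$ factorises, so it is an activity. The function $K_+(U)$ is computed from $v$, $Q$ and polymers inside $U$. Hence the iterated coupling constants do not depend on the torus.

\section{Estimates for the Renormalisation Map}\label{s:step}

\begin{proposition}\label{p:step}
Let $\sigma_j/h_j\le\eps$, where $\eps$ is small depending on $L$. Suppose that $\|V-\bar g_js^4\|_j\le\delta$ and $\|K\|_j\le\eps^{1/2}$. Then
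\[
\|Q\|_j\le C\|K\|_j,\qquad\|K_+\|_{j+1}\le\tfrac12L^{-1/4}\|K\|_j+C_L\eps .
\]
The second bound also holds for $U\mapsto e^{W(U)}K_+(U)$ if $W$ has no quartic term and $\|W\|_{j+1}\le\delta$.
\end{proposition}

The proof uses two lemmas. Quantities on scale $j+1$ carry the index $+$.

\begin{lemma}[Stability]\label{l:stab}
There is $\delta_0>0$, independent of $L$, with the following properties. If $\|W-\bar g_js^4\|_j\le\delta_0$, and $Y\subset B$ omits at most $\delta_0n_j$ sites, then
\[
(1+\|s\|_B)^8\,|e^{-W(Y)}|_{B,s}\le Ce^{\frac14H_B^2-2M_B^2}.
\]
If $W$ has no quartic term and $\|W\|_j\le\delta_0$, then $|e^{W(B)}|_{B,s}\le Ce^{\frac12H_B^2+M_B^2}$.
\end{lemma}

\begin{proof}
In the norm $\|\cdot\|_B$, the field differs by at most $CH_B$ from an affine function of $x_\pa$. Since $\ell_j\ge2$, an affine function is controlled by its mean square on $B$. Hence
\begin{equation}\label{e:sob}
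\|s\|_B\le C(M_B+H_B).
\end{equation}
Define $M_Y$ like $M_B$, with the sum restricted to $Y$. Then $M_Y^2\ge M_B^2-\delta_0\|s\|_B^2$. By the Cauchy--Schwarz inequality,
\[
\operatorname{Re}W(Y)\ge\tfrac12M_Y^4-C\delta_0(1+\|s\|_B^2)\ge3M_B^2-C\delta_0\|s\|_B^2-C .
\]
Now use \eqref{e:sob} together with $|e^F|_s\le e^{\operatorname{Re}F(s)}(1+|F|_s)^{12}$ and $|W(Y)|_{B,s}\le C(1+\|s\|_B)^4$. The second claim follows in the same way from $|W(B,s)|\le C\delta_0(1+\|s\|^2_B)$.
\end{proof}

\begin{lemma}[Contraction]\label{l:contr}
Let $F$ be an even function of $s|_{(B^*)^+}$ which satisfies \eqref{e:irr}, and let $U=\overline{B^*}$. If $h_+/h\le2\Lambda^{-1/4}$, then
\[
|F|^+_{U,s}\le C\Lambda^{-1}L^{-1/2}(1+\|s\|^+_U)^6\sup_{0\le u\le1}|F|_{B^*,us}.
\]
\end{lemma}

\begin{proof}
In degree $n$ we have $\|\chi\|_{B^*}\le C\Lambda^{-n/4}\|\chi\|_U^+$. By \eqref{e:taylor} with $r=6$, it remains to bound $D^nF(0)\chi$ for $n=2,4$ and $\|\chi\|^+_U\le1$.

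For $n=2$, subtract from $\chi$ its Newton polynomial of degree $2$ at the lowest corner of $(B^*)^+\times(B^*)^+$. This does not change $D^2F(0)\chi$. By \eqref{e:gain}, the $j$-scaled derivatives of the remainder of total order at least $3$ are at most $h_+^2/(LL_\perp)$. The derivatives of lower order vanish at the corner. Summation along lattice paths, in decreasing order, gives the same bound for them up to a constant. The remainder thus has norm at most
\[
C\Lambda^{-1/2}(LL_\perp)^{-1}\le C\Lambda^{-1}L^{-1/2},
\]
by \eqref{e:ratios}. For $n=4$, subtract a constant. The remainder has norm at most $C\Lambda^{-1}L^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
\emph{Step 1: the factors.} Put $\tilde G(X)=\exp\sum_{B\subset X}(2H_B^2-\frac12M_B^2)$. For small $\eps$,
\[
G(X,s+\zeta)\le\tilde G(X,s)\exp\sum_{B\subset X}3\|\zeta\|_B^2\le\tilde G(X,s)\,\Xi(X)^{1/2}.
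\]
Lemmas~\ref{l:gauss} and~\ref{l:Pi} then give $\|Q\|_j\le C\|K\|_j$. Also $\|V_{j+1}(v)-V\|_j\le C_L\eps^2$. With $\theta=\eps+\|K\|_j$ we get $\|\tilde V-V\|_j+\|S\|_{j+1}\le C_L\theta$. For small $\delta$, Lemma~\ref{l:stab} therefore applies to $\tilde V$ on both scales, and to $S+W$ on scale $j+1$.

Interpolate from $s+\zeta$ to $s$, and then from $V$ to $\tilde V$. This yields
\[
|\delta I(B)|_{B,s}\le C_L\theta\,\tilde G(B)\,\Xi(B),\qquad|\tilde I^B|_{B,s}\le C\tilde G(B).
\]
For a $(j+1)$-block $B'$, the relations \eqref{e:ratios} and \eqref{e:gain} give
\[
\sum_{B\subset B'}H_B^2\le2\Lambda^{1/2}L_\perp^{-2}H_{B'}^2\le2L^{-1/2}H_{B'}^2,\qquad
\sum_{B\subset B'}M_B^2\ge\tfrac12\Lambda^{1/2}M_{B'}^2 .
\]
Hence
\begin{equation}\label{e:Gt}
\tilde G(U)\le\exp\sum_{B'\subset U}\big(\tfrac14H_{B'}^2-2M_{B'}^2\big).
\end{equation}

Call the blocks of $Y$ and the components of $Z$ in \eqref{e:Kplus} \emph{pieces}. Give a block of $Y$ the weight $C_L\theta$, and a component $Z'$ the weight $\|K\|_j/\Gamma(Z')$. Including the factor $e^{(S+W)(U)}$, each term of \eqref{e:Kplus} is at most $C^{\Lambda|U|_{j+1}}G_+(U)$ times the product of its weights. There are at most $3^{\Lambda|U|_{j+1}}$ terms.

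\emph{Step 2: large polymers and non-linear terms.} A connected polymer with at most $L$ blocks meets at most $8$ blocks of the next scale. Cut a tour of a spanning tree of a connected $X$ into segments of $L$ blocks. This gives $|\overline X|_{j+1}\le8\lceil2|X|_j/L\rceil$. So, for large $X$,
\[
|X|_j\ge\tfrac98|\overline X|_{j+1},\qquad\Gamma(X)\ge\Gamma_+(\overline X)\,A^{|\overline X|_{j+1}/8}.
\]
Choose $A$ large depending on $L$. The terms with a single large piece then contribute at most $L^{-1/2}\|K\|_j$ to $\|K_+\|_{j+1}$.

A term with $n\ge2$ pieces has $|Y\cup Z|_j\ge\frac98|U|_{j+1}-9n$, because $\pi$ maps each small component to at most $8$ blocks. The product of its weights is at most $(C_L\theta A^{17})^nA^{-9|U|_{j+1}/8}$. These terms contribute at most $C_L\theta^2\le C_L\eps$.

\emph{Step 3: one small piece.} These terms occur only if $|U|_{j+1}\le8$. Group them by the root $B$. We have $\E_j\delta I(B)=-I^BQ(B)$ up to an error of norm $C_L(\eps+\theta^2)\tilde G(B)$. Replacing $\tilde I$ by $I$ on the remaining blocks of $B^*$ costs $C_L\theta^2$. Up to $C_L\eps$ in norm, we are left with
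\[
e^{(S+W)(U)}\sum_{B:\ \overline{B^*}=U}\tilde I^{U\setminus B^*}F_B,\qquad F_B=I^{B^*}\big(J(B)-Q(B)\big).
\]
The property \eqref{e:irr} is preserved under multiplication by an even function, so $F_B$ has it. In $F_B$ the factor $e^{V(X)}$ of \eqref{e:Q} cancels against $I^X$. Thus $|F_B|_{B^*,s}\le C\|K\|_j\tilde G(B^*)$, and
\[
\sup_{0\le u\le1}|F_B|_{B^*,us}\le C\|K\|_j\exp\sum_{B'\subset U}\tfrac14H_{B'}^2 .
\]
Apply Lemma~\ref{l:contr} to $F_B$, and Lemma~\ref{l:stab} on scale $j+1$ to the other two factors. Each summand is at most $C\Lambda^{-1}L^{-1/2}\|K\|_jG_+(U)$, and there are at most $8\Lambda$ of them. For large $L$ the proposition follows.
\end{proof}

We shall iterate the proposition with numbers $\eps_j\ge\sigma_j/h_j$ such that $\eps_{j+1}\ge\frac34L^{-1/4}\eps_j$. As long as $\|V-\bar g_js^4\|_j\le\delta$, it preserves the bounds
\begin{equation}\label{e:Kj}
\|K_j\|_j\le C_L\eps_j,\qquad\|Q_j\|_j\le C_L\eps_j .
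\end{equation}

For $\xi=\infty$ we take $\eps_j=\sigma_j/h_j=\bar g_j^{1/4}\ell_j^{1-D/4}$. Write $v_j=(g_j,\tau_j,z_j)$ and $u_{j+1}=u_j+\Delta u$. Then \eqref{e:Kj} gives
\begin{equation}\label{e:first}
\frac{|g_{j+1}-g_j|}{\bar g_j}+\frac{\ell_j^2|\tau_{j+1}-\tau_j|+|z_{j+1}-z_j|}{\eps_j^2}+n_j|u_{j+1}-u_j|\le C_L\eps_j .
\end{equation}

\section{The Renormalisation Map to Second Order}\label{s:second}

For $D=5$ the errors in \eqref{e:first} are summable. For $D=4$ we need more. In this section $D=4$ and $\xi=\infty$, so that $\eps_j^4=\bar g_j$. Put
\[
|v|_j=|g|+\ell_j^2|\tau|+|z|,\qquad|(u,v)|_j=\ell_j^4|u|+|v|_j .
\]

\begin{proposition}\label{p:second}
There are homogeneous quadratic maps $\Psi_j=(\Psi_j^u,\Psi_j^g,\Psi_j^\tau,\Psi_j^z)$ of $v$, with $\Psi_0=0$ and $|\Psi_{j+1}(v)-\Psi_j(v)|_j\le C_L|v|_j^2$, which have the following properties.

{\rm(i)} Fix $C_*$. Let $K_0=0$, and suppose that for all $i\le j$ we have $\|V_i(v_i)-\bar g_is^4\|_i\le\delta$ and $|v_i|_i\le C_*\bar g_i$, with $\bar g_i$ small depending on $L$ and $C_*$. Then
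\begin{equation}\label{e:second}
\big|(u_{j+1}-u_j,v_{j+1}-v_j)-(\Psi_{j+1}-\Psi_j)(v_j)\big|_j\le C_L\bar g_j^{5/2}.
\end{equation}

{\rm(ii)} There are $\beta=\beta(q)\in[c,C_L]$, matrices $\beta'_j$, and quadratic maps $\Theta_j$ with $\Theta_0=0$ and $|\Theta_j(v)|_j\le C_L|v|_j^2$, such that
\begin{align*}
\Psi_j^g&=-\beta jg^2+\Theta_j^g,&\partial_\tau\Psi_j^\tau&=-\tfrac13\beta jg+\partial_\tau\Theta_j^\tau,\\
\Psi_j^z&=\beta_j'g^2+\Theta_j^z,&\partial_\tau^2\Psi_j^u&=-\tfrac1{18}\beta j+\partial_\tau^2\Theta_j^u .
\end{align*}
In particular $|\beta'_{j+1}-\beta'_j|\le C_L$.
\end{proposition}

\begin{proof}
\emph{Step 1: Taylor coefficients.} We use a second field scale, $h=\eta^{-1/2}\sigma_j$. Let $|F|^\circ$ be the corresponding norm at $s=0$, and let $|K|_j^\circ=\sup_X\Gamma(X)|K(X)|^\circ$, over connected $X$.

Suppose that $K(X)$ is an even polynomial of degree less than $12$ for each connected $X$. Put $J_0(B)=\sum_{X\text{ small, root }B}\E_jK(X)$ and
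\[
(\mathcal L_jK)(U)=\sum_{B:\ \overline{B^*}=U}\big(J_0(B)-(\Pi J_0(B))(B)\big)+\sum_{X\text{ large},\ \overline X=U}\E_jK(X).
\]
Let $\mathcal M_jK$ be the increment of $(u,v)$ produced by $Q=\Pi J_0(B)$.

For this field scale $(1+\|\zeta\|_X)^{12}\le C\,\Xi(X)$. So $|\E_jK(X)|^\circ\le C2^{|X|_j}|K(X)|^\circ$ by \eqref{e:taylor}. Since $h_+/h=\Lambda^{-1/4}$, Lemma~\ref{l:contr} and Step 2 of the previous proof give
\[
|\mathcal L_jK|^\circ_{j+1}\le\tfrac12|K|_j^\circ,\qquad|\mathcal M_jK|_j\le C_L|K|^\circ_j .
\]

Let $\mathcal S_j(v)(U)$ be the sum of the $\E_j$-covariances $\frac12\operatorname{Cov}(V(B),V(B'))$ over the ordered pairs of blocks with $\pi(B\cup B')=U$. Define
\[
\mathcal K_0=0,\qquad\mathcal K_{j+1}(v)=\mathcal L_j\mathcal K_j(v)+\mathcal S_j(v),\qquad\Psi_j(v)=\sum_{i<j}\mathcal M_i\mathcal K_i(v).
\]
Since $|v|_j$ increases with $j$, we have $|\mathcal K_j(v)|_j^\circ\le C_L|v|_j^2$. Moreover $\mathcal K_j(v)(X)=0$ if $|X|_j>16$.

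\emph{Step 2: proof of} (i). We show by induction that
\begin{equation}\label{e:Kind}
|K_j-\mathcal K_j(v_j)|_j^\circ\le\bar g_j^{5/2}.
\end{equation}
In this step the implied constants may depend on $C_*$. We drop the index $j$, and measure all functions at $s=0$ with the second field scale.

Apply \eqref{e:taylor} with $r=12$ to the two field scales, whose ratio is $O(\eps)$. For connected $Z$,
\[
K(Z,s+\zeta)=K_{<12}(Z,s+\zeta)+O(\bar g^3)\,\Xi(Z)/\Gamma(Z).
\]
By \eqref{e:Kind}, the first term is $O(\bar g^2)\Xi(Z)/\Gamma(Z)$. Since $e^{V(X)}=1+O(\bar g)$ for small $X$, the increment of $(u,v)$ is $\mathcal MK_{<12}+O(\bar g^3)$. Thus \eqref{e:Kind} implies \eqref{e:second}.

Next we expand the exponentials, using that the quartic coefficient has positive real part. With $V'=V(B,s+\zeta)$ and $V''=\E V'$,
\[
\delta I(B)=V''-V'+\tfrac12V'^2-\tfrac12V''^2-Q(B)+O(\bar g^3)\,\Xi(B).
\]
The factors $\tilde I$ and $e^S$ are $1+O(\bar g)$ on each block. Insert all this in \eqref{e:Kplus} and sum as in Step 2 of the previous proof. A block of $Y$ now has weight $O(\bar g)$, and a component $Z'$ has weight $O(\bar g^2)/\Gamma(Z')$. The term of first order has expectation zero. We obtain
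\[
K_+=\mathcal LK_{<12}+\mathcal S(v)+O(\bar g^3).
\]
As $|v_+-v|_j=O(\bar g^2)$, this gives $|K_+-\mathcal K_{j+1}(v_+)|^\circ\le\frac12\bar g^{5/2}+O(\bar g^3)$. The induction closes.

\emph{Step 3: proof of} (ii). Run the renormalisation map on formal power series in a variable $\lambda$, starting from $\lambda v$, $u=0$ and $K=0$. By the same algebra, the couplings on scale $j$ are $\lambda(0,v)+\lambda^2\Psi_j(v)$ and the activity is $\lambda^2\mathcal K_j(v)$, modulo $\lambda^3$.

Let $w=\sum_{i<j}C_i$ and take a large torus. The coefficient of $\lambda^2$ in the logarithm of the iterated identity \eqref{e:RG} reads
\begin{equation}\label{e:var}
W(T)=\sum_X\mathcal K_j(v)(X)-\frac12\sum_{n=1}^4\frac1{n!}\big(D^nV(T),w^{\otimes n}D^nV(T)\big).
\end{equation}
Here $V=V_j(v)$ and $W=\Psi_j^u+V_j(\Psi_j^g,\Psi_j^\tau,\Psi_j^z)$. The last sum is the Hermite expansion of the variance of $V_0(v)(T)$ under the covariance $w$.

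We read off the coefficients of $1$, $s^2$ and $s^4$ in $W$ from constant fields $s=m$. We read off its matrix $z$ from the second moments in $x_\pa$ of the quadratic kernel at $s=0$. The first term of \eqref{e:var} contributes $O(|v|_j^2)$ to these coefficients, in the norm $|\cdot|_j$. Let $\nu=\tau-6gC_{\ge j}(0)$ be the coefficient of $s^2$ in $V$. The remaining terms are as follows.

\begin{itemize}
\item The term $n=1$ vanishes on constants, since $\hat w(0)=0$. Its quadratic part has the symbol $-2(\nu+z(k))^2\hat w(k)$. By \eqref{e:lowR} we have $0\le\hat w\le C\ell_j^4\omega$. So its contribution to $z$ is $O(\ell_j^4|\nu|^2)=O(|v|_j^2)$.
\item The quadratic part of the term $n=2$ is a multiple of $\sum_xs(x)^2$, so it does not contribute to $z$. On constants, its value per site is
\[
-\int\hat w(k)^2\big(6gm^2+\nu+z(k)\big)^2\frac{d^3k}{(2\pi)^3}.
\]
\item The terms $n=3,4$ are multiples of $g^2$ and have degree at most $2$ in $s$.
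\end{itemize}

It remains to compute $\int\hat w^2$, where $\hat w=(1-R_j)\omega/\cA$. Taylor expansion gives
\[
\frac\omega\cA=\frac{|k_\pa|^2}{\gamma k_3^2+|k_\pa|^2\,k_\pa\cdot(1+q)k_\pa}+O(1).
\]
The leading term has degree $-2$ under $(k_\pa,k_3)\mapsto(rk_\pa,r^2k_3)$, and $d^3k$ has degree $4$. With \eqref{e:symb} and \eqref{e:lowR} we conclude that
\[
36\int\hat w^2\frac{d^3k}{(2\pi)^3}=\beta j+O(1)
\]
for some $\beta\in[c,C_L]$.

Up to bounded terms, the coefficient of $s^4$ in $W$ is therefore $-\beta jg^2$. That of $s^2$ is $-\frac13\beta jg\tau$ plus terms independent of $\tau$. The constant is $-\frac1{36}\beta j\tau^2$ plus terms affine in $\tau$. Passing to Wick coordinates is a bounded triangular map: it adds a multiple of the quartic coefficient to $\tau$, and multiples of the other coefficients to $u$. It preserves this structure, and (ii) follows.
\end{proof}

\section{Fine-tuning of the Initial Conditions}\label{s:tune}

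In this section $\xi=\infty$. Given real $(\tau_0,z_0)$, put
\[
q=-2z_0,\qquad v_0=(g,\tau_0,z_0),\qquad\nu=\tau_0-6gC_{\ge0}(0),\qquad K_0=0 .
\]
Define $u_0$ by $gs^4+\nu s^2+\nabla_\pa s\cdot z_0\nabla_\pa s=V_0(v_0)+u_0$. The term $z_0$ compensates for the change of covariance from \eqref{e:model} to $\omega/\cA$. By \eqref{e:RG},
\begin{equation}\label{e:rep}
f_N(\nu,m)=c_N(q)+u_j-\frac1{|T_N|}\log\E_{\ge j}(I_j\circ K_j)(m+\zeta).
\end{equation}
The constant $c_N(q)$ comes from the Gaussian normalisation. It is a Riemann sum of a bounded function which is continuous away from $k=0$, so it converges to a limit $c(q)$. For real data $I_j\circ K_j>0$, since it is a multiple of a Gaussian integral of $e^{-V_0(T)}$.

\subsection{The critical trajectory}

\begin{proposition}\label{p:crit}
For small $g$ there is $(\tau_0,z_0)$ for which the flow, with $\bar g_j=g_j$, exists on all scales and satisfies \eqref{e:Kj}. Moreover:
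\begin{align*}
D=5:&\qquad\ell_j^2|\tau_j|+|z_j|\le C_L\eps_j^3,&&g_j\to g_\infty>0;\\
D=4:&\qquad\ell_j^2|\tau_j|+|z_j|\le C_Lg_j,&&g_j\sim(\beta j)^{-1}.
\end{align*}
\end{proposition}

\begin{proof}
For $D=5$ put $y_j=(\tau_j,z_j)$ and $d_j=C_1\eps_j^3$. For $D=4$ put $y_j=(\tau_j,z_j-\Theta_j^z(v_j))$ and $d_j=C_1g_j$. We claim that for large $C_1$ and then small $g$, the bounds $|y_i|_i\le2d_i$ for $i\le n$ imply
\begin{equation}\label{e:tail}
\sum_{i=j}^n|y_{i+1}-y_i|_j\le d_j\qquad(j\le n).
\end{equation}
Under these bounds Proposition~\ref{p:step} applies at each step. For $D=5$, the claim follows from \eqref{e:first}, because $\eps_i$ decays geometrically.

For $D=4$, induction gives $|v_i|_i\le(2C_1+2)g_i$, so Proposition~\ref{p:second} applies. For $\hat g_j=g_j-\Theta_j^g(v_j)$ it yields
\begin{equation}\label{e:gflow}
\hat g_{j+1}=\hat g_j-\beta\hat g_j^2+O(\hat g_j^{5/2}).
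\end{equation}
Hence $\sum_{i=j}^ng_i^2\le2g_j/\beta$. The second component of $y_{i+1}-y_i$ is $(\beta_{i+1}'-\beta_i')g_i^2+O(g_i^{5/2})$. This is at most $C_Lg_i^2$, with a constant independent of $C_1$. The first component is $O(C_1^2g_i^2\ell_i^{-2})$. This proves \eqref{e:tail}.

Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\vartheta_j=\prod_{i\le j}\vartheta(|y_i|_i/d_i)$, and stop the flow when this product vanishes. Consider the map
\[
y_0\longmapsto-\sum_{j\ge0}\vartheta_j\,(y_{j+1}-y_j).
\]
Each term depends on finitely many Gaussian integrals and is continuous in $y_0$. By \eqref{e:tail}, the series converges uniformly and the map sends the ball $|y_0|_0\le d_0$ to itself. Brouwer's theorem gives a fixed point.

At the fixed point $\vartheta_0=1$. If $\vartheta_{j-1}=1$, then $y_j=-\sum_{i\ge j}\vartheta_i(y_{i+1}-y_i)$. So $|y_j|_j\le d_j$ and $\vartheta_j=1$. The flow is therefore never stopped. The statements on $g_j$ follow from \eqref{e:first} and \eqref{e:gflow}.
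\end{proof}

We fix this trajectory. It defines $\nu_c$, $q$ and the reference couplings $\bar g_j$. In both cases $\eps_j\to0$.

\subsection{Trajectories near the critical one}
Replace $\tau_0$ by $\tau_0+t$ with $t\in\mathbb C$, keeping $q$ and $\bar g_j$ fixed. Then $\nu=\nu_c+t$, and $u_0$ is affine in $t$. Dots denote $t$-derivatives at $t=0$. Put
\[
a_j=\dot\tau_j,\qquad r_j=\frac{\delta\eps_j^2}{4\ell_j^2a_j}=\frac{\delta}{4a_j}\Big(\frac{\bar g_j}{n_j}\Big)^{1/2}.
\]
The condition $|t|\le r_j$ says that $\|a_jts^2\|_j\le\delta/4$.

\begin{proposition}\label{p:near}
For $|t|\le r_j$ the flow exists up to scale $j+1$, is analytic in $t$ and satisfies \eqref{e:Kj}. Moreover
\begin{gather}
\|V_j(v_j(t))-\bar g_js^4-a_jts^2\|_j\le C_L\eps_j,\label{e:Vt}\\
c(q)+u_j(t)=f_0+f_1t+\tfrac12\ddot u_jt^2+O(\eps_j/n_j),\label{e:ut}
\end{gather}
with constants $f_0,f_1$. If $D=5$, then $a_j\to a_\infty>0$ and $\ddot u_j$ converges. If $D=4$, then $j^{1/3}a_j$ has a positive limit and $\ddot u_j\sim-a_j^2/(6\bar g_j)$.
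\end{proposition}

\begin{proof}
\emph{Step 1: first order.} We argue by induction on $j$. Suppose that \eqref{e:first} holds at step $i$ on the disc $|t|\le r_i$, for each $i<j$. Cauchy's estimate gives $a_{i+1}/a_i=1+O(\eps_i)$. Since $a_0=1$, the $a_i$ are positive, and
\[
r_{i+1}/r_i=L^{-D/2}(1+O(\eps_i)).
\]
On $|t|\le r_j$, the Taylor remainder of order $n$ of the $i$-th increment is at most $C(r_j/r_i)^n$ times its bound in \eqref{e:first}. Use this with $n=1$ for $g$ and $z$, and with $n=2$ for $\tau$. Measured on scale $j$, the sums over $i$ are geometric and are dominated by $i=j-1$. With Proposition~\ref{p:crit} this gives \eqref{e:Vt}, with a constant independent of $j$. Hence Proposition~\ref{p:step} applies at step $j$.

For $u$ take $n=3$. The remainders sum to $O(\eps_j/n_j)$. The Taylor terms of order $n$ of the increments with $i\ge j$ sum to at most
\[
C_L\sum_{i\ge j}\eps_in_i^{-1}(r_j/r_i)^n .
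\]
This is $O(\eps_j/n_j)$ for $n=0,1$, which proves \eqref{e:ut}. If $D=5$, the $\eps_i$ are summable. Then $a_j$ has a positive limit, and $|\ddot u_{i+1}-\ddot u_i|\le C_L\eps_ia_i^2/\bar g_i$ is summable.

\emph{Step 2: second order.} Let $D=4$, and consider the smaller discs $|t|\le r'_j=\bar g_j/(\ell_j^2a_j)$. Repeat the induction, now with the increments bounded by $O(\bar g_i^2)$ through Proposition~\ref{p:second}. On $|t|\le r_j'$ it gives
\[
|v_j(t)-v_j(0)-(0,a_jt,0)|_j=O(\bar g_j^2).
\]
So $|v_j(t)|_j\le C_L\bar g_j$, and \eqref{e:second} holds on this disc. By Cauchy's estimate,
\[
|\dot v_j-(0,a_j,0)|_j=O(\bar g_j^2/r_j'),\qquad|\ddot v_j|_j=O(\bar g_j^2/r_j'^2).
\]

Differentiate \eqref{e:second}, again using Cauchy's estimate for the error. Put $\theta_j=\partial_\tau\Theta^\tau_j(v_j(0))=O(\bar g_j)$ and $\theta'_j=\partial_\tau^2\Theta_j^u=O(1)$. We find
\begin{align}
a_{j+1}/a_j&=1-\tfrac13\beta\bar g_j+\theta_{j+1}-\theta_j+O(\bar g_j^{3/2}),\label{e:aflow}\\
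\ddot u_{j+1}-\ddot u_j&=a_j^2\big(-\tfrac1{18}\beta+\theta'_{j+1}-\theta'_j+O(\bar g_j^{1/2})\big).\label{e:uflow}
\end{align}
By \eqref{e:gflow} and \eqref{e:aflow}, the increments of $\log a_j-\frac13\log\hat g_j-\theta_j$ are $O(\bar g_j^{3/2})$, which is summable. So $j^{1/3}a_j$ has a positive limit.

The sequence $a_j^2$ has bounded variation. Summation by parts therefore shows that the terms with $\theta'$ in \eqref{e:uflow} have bounded sums. Hence
\[
\ddot u_j\sim-\frac\beta{18}\sum_{i<j}a_i^2\sim-\frac{\beta ja_j^2}6\sim-\frac{a_j^2}{6\bar g_j}.\qedhere
\]
\end{proof}

\section{Proofs of the Main Results}\label{s:proofs}

\subsection{The free energy}

\begin{proposition}\label{p:laplace}
For real $t,m$ with $|t|\le r_j$ and $|m|\le h_j$,
\[
f(t,m)=c(q)+u_j(t)+\Phi(a_jt,\bar g_j,m)+O(\eps_j^{1/2}/n_j).
\]
\end{proposition}

\begin{proof}
Write $\eps=\eps_j$, $T=T_N$, $\mathsf P(s)=\bar g_js^4+a_jts^2$ and $\Phi=\Phi(a_jt,\bar g_j,m)$. We estimate the expectation in \eqref{e:rep}.

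\emph{Upper bound.} Let $\mathsf l$ be the tangent at $m$ to the convex envelope of $\mathsf P$. Then
\[
\mathsf l\le\mathsf P,\qquad\mathsf l(m)=\Phi,\qquad n_j|\mathsf l(s)|\le C(1+|s|/h_j).
\]
In particular $\mathsf P-\mathsf l\ge\max(0,\frac12\bar g_js^4-C/n_j)$. Together with \eqref{e:Vt} and \eqref{e:sob}, this gives
\[
V(B)\ge\sum_{x\in B}\mathsf l(s(x))-C_L\eps(1+H_B^2).
\]
Also $M_B^2\ge\sum_{x\in B}\mathsf l(s(x))-C$. So for connected $X$,
\[
|K_j(X)|\le\frac{C_L\eps\,C^{|X|_j}}{\Gamma(X)}\exp\Big(-\sum_{x\in X}\mathsf l(s(x))+\sum_{B\subset X}H_B^2\Big).
\]
The field $s=m+\zeta$ has mean $m$, so $\sum_{x\in T}\mathsf l(s(x))=|T|\Phi$. For large $A$, the sum of $C^{|X|_j}/\Gamma(X)$ over the connected $X$ containing a given block is at most $C_L$. Dropping the compatibility constraint between components, we get
\[
(I_j\circ K_j)(m+\zeta)\le\exp\Big(-|T|\Phi+C_L\eps|T|_j+\sum_BH_B^2\Big).
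\]
The quantity $H_B$ depends only on $\zeta$. By Lemma~\ref{l:gauss}(b) and Jensen's inequality, $\E_{\ge j}\exp\sum_BH_B^2\le\exp(C_L\eps^2|T|_j)$.

\emph{Lower bound.} The minima of $\mathsf P$ lie in $[-h_j,h_j]$. So there is a trigonometric polynomial $\phi$ on $\R/\Z$ with mean $m$ such that $|\phi|\le h_j$ and $\int\mathsf P(\phi)\le\Phi+\eps/n_j$. For instance, one can take a constant or a Fej\'er mean of a function with two values. Put
\[
\phi_N(x)=\phi(2^{-N}x_1),\qquad\Omega=\{\|\zeta\|_B\le\eps^{1/2}\text{ for all }B\}.
\]

The set $\Omega$ is an intersection of $|T|_j$ symmetric convex sets. By Lemma~\ref{l:gauss}(b), each of them has probability at least $1-C\eps$. Symmetric convex sets are positively correlated under a centred Gaussian measure \cite{Roy}. Hence $\Omega$ has probability at least $e^{-C\eps|T|_j}$.

The function $\phi_N-m$ has finitely many modes $(k_1,0,0)$, and on these $\hat C_{\ge j}\to\infty$ as $N\to\infty$. Its squared Cameron--Martin norm is therefore $o(|T|)$. As $\Omega$ is symmetric, the event $s\in\phi_N+\Omega$ has probability at least $e^{-C\eps|T|_j-o(|T|)}$.

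On this event, for large $N$, we have $\|s\|_B\le2$ for all $B$, and
\[
V(T)\le|T|\Phi+C_L\eps^{1/2}|T|_j .
\]
Furthermore $e^{V(T)}I_j\circ K_j$ is the partition function of non-touching connected polymers with the real weights $\mathsf w(X)=e^{V(X)}K_j(X)$. They satisfy $|\mathsf w(X)|\le C_L\eps\,C^{|X|_j}/\Gamma(X)$. Hence
\[
\sum_{X\text{ touching }X'}|\mathsf w(X)|e^{|X|_j}\le C_L\eps|X'|_j .
\]
By the Koteck\'y--Preiss theorem \cite{KP}, the cluster expansion then converges, and this partition function equals $e^{O(\eps)|T|_j}$. Outside the event we use $I_j\circ K_j>0$. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:landau} and~\ref{t:LK}]
Given a small $(t,m)\ne(0,0)$, let $j$ be maximal with $|t|\le r_j$ and $|m|\le h_j$. Then $j\to\infty$ as $(t,m)\to(0,0)$, and
\[
n_j^{-1}\asymp a_j^2t^2/\bar g_j+\bar g_jm^4 .
\]
By \eqref{e:ut} and Proposition~\ref{p:laplace},
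\[
f(t,m)=f_0+f_1t+\tfrac12\ddot u_jt^2+\Phi(a_jt,\bar g_j,m)+o(n_j^{-1}).
\]
Replacing $a_j$ and $\bar g_j$ by asymptotic equivalents changes $\Phi$ by $o(n_j^{-1})$.

For $D=5$, take $\mathsf a=a_\infty$, $\mathsf g=g_\infty$ and $f_2=\frac12\lim\ddot u_j$. For $D=4$ we have $\mathsf L\sim2j\log L$. So there are $\mathsf a,\mathsf g>0$ with
\[
a_j\sim\mathsf a\mathsf L^{-1/3},\qquad\bar g_j\sim\mathsf g\mathsf L^{-1},\qquad
\tfrac12\ddot u_j\sim-\frac{\mathsf a^2}{12\mathsf g}\mathsf L^{1/3}.\qedhere
\]
\end{proof}

\subsection{The flow beyond the correlation length}\label{s:massive}
Let $t>0$ be small, and let $j_0\ge1$ be maximal with $t\le r_{j_0}$. Write $\eps=\eps_{j_0}$, $\bar g=\bar g_{j_0}$ and $\tau=a_{j_0}t$. Then $\tau\asymp\eps^2\ell_{j_0}^{-2}$. Let $\xi$ be the power of $2$ with $1\le\xi^2\tau<4$. Since $\xi\asymp\ell_{j_0}/\eps$, this choice of $\xi$ does not change the blocks up to scale $j_0$.

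For $\kappa\in[\tau,4\tau]$, we move the factor $\exp(-\frac\kappa2\sum_xs(x)^2)$ from $I_{j_0}\circ K_{j_0}$ into the Gaussian measure. The remaining covariance becomes
\begin{equation}\label{e:Anew}
\hat C'=\frac{\omega R_{j_0}}{\cA'},\qquad\cA'=\cA+\kappa\omega R_{j_0}.
\end{equation}
The range of $\cA'$ is at most one $j_0$-block. It satisfies \eqref{e:ell} for this $\xi$, with constants independent of $L$, $p_0$ and $c_0$. Indeed, $R_{j_0}\ge\frac12$ where $\rho(k)\ge\ell_{j_0}$, by \eqref{e:lowR}, and $\kappa\omega\le C\cA$ elsewhere. So Section~\ref{s:frd} applies from scale $j_0$ on.

We Wick order $V-\frac\kappa2s^2$ with respect to $C'$ and remove the resulting constant. The activity is thereby multiplied by $e^{W(X)}$, where $W$ is $\frac\kappa2s^2$ plus a constant and $\|W\|_{j_0}\le\delta$. By the last statement of Proposition~\ref{p:step}, its norm is still $O(\eps)$. By \eqref{e:Vt}, the new coupling of $s^2$ is
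\begin{equation}\label{e:newtau}
\tau_{j_0}=\tau-\kappa/2+O(\eps\tau).
\end{equation}

\begin{lemma}\label{l:massive}
For some $\kappa=2\tau(1+O(\eps))$, the new flow exists on all scales and satisfies \eqref{e:Kj} with $\eps_j\to0$.
\end{lemma}

\begin{proof}
For $j\ge j_0$ take $\bar g_j=\bar g$ and $\eps_j=\eps\min(1,\xi/\ell_j)^{1/4}$. Then $\sigma_j/h_j\le\eps_j$ and $\sum_j\eps_j=O(\eps|\log\eps|)$. As long as the flow exists, \eqref{e:Kj} gives $g_j/\bar g=1+O(\eps|\log\eps|)$.

The weight of $z$ in $\|\cdot\|_j$ is $(n_j/\bar g)^{1/2}\ell_j^{-2}$. Up to the length $\xi$ it grows by a total factor of at most $(\xi/\ell_{j_0})^{1/2}=O(\eps^{-1/2})$, and afterwards it decreases. So the term $z_j$ has norm $O(\eps^{1/2}|\log\eps|)$.

It remains to control $\mu_j=n_jh_j^2\tau_j$, which satisfies
\[
\mu_{j+1}=\Lambda^{1/2}\big(\mu_j+O(\eps_j)\big).
\]
Choose $C_2$ so large that $\mu_j=\pm C_2\eps_j$ implies $\pm\mu_{j+1}>C_2\eps_{j+1}$. Consider the set of $\kappa$ for which $\mu_j$ first leaves $[-C_2\eps_j,C_2\eps_j]$ upwards, and the set for which it first leaves downwards. They are disjoint and relatively open. By \eqref{e:newtau}, they contain $\tau$ and $4\tau$ respectively. So some $\kappa$ belongs to neither set. For this value the flow never leaves the domain of Proposition~\ref{p:step}, and \eqref{e:newtau} gives $\kappa=2\tau(1+O(\eps))$.
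\end{proof}

\subsection{The modulus and the scaling limits}

\begin{proof}[Proof of Theorems~\ref{t:modulus} and~\ref{t:scaling}]
For $t>0$ run the flow of Lemma~\ref{l:massive} on $T_N$. For $t=0$ run the critical flow on $T_N^*$. Stop at the last admissible scale $j$. In both cases $|T|_j$ stays bounded and $\eps_j\to0$ as $N\to\infty$. Put
\[
F_N(\phi)=\E_{\ge j}(I_j\circ K_j)(\phi+\zeta).
\]
By Lemma~\ref{l:stab} and \eqref{e:Kj}, we have $|I_j\circ K_j|_{T,s}\le C^{|T|_j}\exp\sum_BH_B^2$. By Lemma~\ref{l:gauss}(c), this bound is uniformly integrable and $\|\zeta\|_T\to0$ in probability. Since $\|K_j\|_j\to0$, we conclude that
\begin{equation}\label{e:F}
F_N(\phi_N)\to1\qquad\text{whenever }[\phi_N]_T=o(h_j).
\end{equation}
Likewise $|F_N|_{T,0}$ stays bounded.

Let $t>0$. Since $\sum_x\zeta(x)=0$, the representation \eqref{e:rep} becomes
\[
f_N(\nu_c+t,m)=\text{const}+\tfrac\kappa2m^2-|T_N|^{-1}\log F_N(m).
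\]
The second derivative of $\log F_N$ at $m=0$ is bounded by a constant times $h_j^{-2}\le(\bar g|T_N|)^{1/2}$. Hence $\partial_m^2f_N(\nu_c+t,0)\to\kappa$. As $t\downarrow0$ we have $\eps_{j_0}\to0$, so $\kappa\sim2a_{j_0}t$. The asymptotics of $a_j$ now give Theorem~\ref{t:modulus}.

For Theorem~\ref{t:scaling}(i), let $w=\sum_{i<j_0}C_i$. Completing the square, first for $w$ and then for $C'$, gives
\[
\big\langle e^{(\psi_N,s)}\big\rangle=e^{\frac12(\psi_N,\Sigma\psi_N)}\,\frac{F_N(\phi_N)}{F_N(0)},
\]
where
\[
\Sigma=w-\kappa w^2+(1-\kappa w)^2C',\qquad\phi_N=\big(w+(1-\kappa w)C'\big)\psi_N .
\]
On the finitely many modes $2^{-N}k$ of $\psi_N$, we have $\hat w\to0$ and $\hat C'\to\omega_0/(\gamma|k_\perp|^2+\kappa\omega_0)$. Moreover $[\phi_N]_T$ is at most a constant times $|T_N|^{-1/2}$, which is $o(h_j)$. So \eqref{e:F} gives (i).

For (ii), the same formula holds with $\Sigma=C_{\ge0}$ and $\phi_N=C_{\ge0}\psi_N$. Now $[\phi_N]_T$ is at most a constant times $\sigma_j=\eps_jh_j$, so \eqref{e:F} applies again. Finally, $4^{-N}\omega/\cA$ evaluated at $(2^{-N}k_\pa,4^{-N}k_\perp)$ converges to the symbol in (ii).
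\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y, S.~M\"uller, \emph{Cauchy--Born rule from microscopic models with non-convex potentials}, arXiv:1910.13564.

\bibitem{Ah} A.~Aharony, \emph{Critical behavior of magnets with dipolar interactions. V. Uniaxial magnets in $d$ dimensions}, Phys. Rev. B 8 (1973), 3363.

\bibitem{AKG} G.~Ahlers, A.~Kornblit, H.~J.~Guggenheim, \emph{Logarithmic corrections to the Landau specific heat near the Curie temperature of the dipolar Ising ferromagnet LiTbF$_4$}, Phys. Rev. Lett. 34 (1975), 1227.

\bibitem{BBS} R.~Bauerschmidt, D.~C.~Brydges, G.~Slade, \emph{Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model}, J. Stat. Phys. 157 (2014), arXiv:1403.7424.

\bibitem{BK} M.~Biskup, R.~Koteck\'y, \emph{Phase coexistence of gradient Gibbs states}, Probab. Theory Related Fields 139 (2007).

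\bibitem{Bry} D.~C.~Brydges, \emph{Lectures on the renormalisation group}, IAS/Park City Math. Ser. 16, Amer. Math. Soc., 2009.

\bibitem{BS} D.~C.~Brydges, G.~Slade, \emph{A renormalisation group method}, parts I, II, IV and V, J. Stat. Phys. 159 (2015).

\bibitem{BT} D.~C.~Brydges, A.~Talarczyk, \emph{Finite range decompositions of positive-definite functions}, J. Funct. Anal. 236 (2006).

\bibitem{BY} D.~C.~Brydges, H.-T.~Yau, \emph{Grad $\phi$ perturbations of massless Gaussian fields}, Comm. Math. Phys. 129 (1990).

\bibitem{BCS} S.~Buchholz, C.~Cotar, F.~Schweiger, \emph{Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field}, arXiv:2608.14526.

\bibitem{CDM} C.~Cotar, J.-D.~Deuschel, S.~M\"uller, \emph{Strict convexity of the free energy for a class of non-convex gradient models}, Comm. Math. Phys. 286 (2009).

\bibitem{Cow} R.~A.~Cowley, \emph{Acoustic phonon instabilities and structural phase transitions}, Phys. Rev. B 13 (1976), 4877.

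\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, R.~S\'en\'eor, \emph{Construction and Borel summability of infrared $\Phi^4_4$ by a phase space expansion}, Comm. Math. Phys. 109 (1987).

\bibitem{FIS} R.~Folk, H.~Iro, F.~Schwabl, \emph{Critical statics of elastic phase transitions}, Z. Phys. B 25 (1976), 69.

\bibitem{FS} T.~Funaki, H.~Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).

\bibitem{GK} K.~Gaw\c{e}dzki, A.~Kupiainen, \emph{Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model}, Comm. Math. Phys. 99 (1985).

\bibitem{GOS} G.~Giacomin, S.~Olla, H.~Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. 29 (2001).

\bibitem{HT} T.~Hara, H.~Tasaki, \emph{A rigorous control of logarithmic corrections in four-dimensional $\varphi^4$ spin systems. II}, J. Stat. Phys. 47 (1987).

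\bibitem{KP} R.~Koteck\'y, D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986).

\bibitem{LK} A.~I.~Larkin, D.~E.~Khmel'nitskii, \emph{Phase transition in uniaxial ferroelectrics}, Sov. Phys. JETP 29 (1969), 1123.

\bibitem{Loh} M.~Lohmann, \emph{Critical exponent for the magnetization of the weakly coupled $\phi^4_4$ model}, arXiv:1810.13138.

\bibitem{NS} A.~Naddaf, T.~Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. 183 (1997).

\bibitem{Roy} T.~Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014).

\end{thebibliography}

\end{document}
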